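\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,euscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{examples}[thm]{Examples}

\newcommand\Qb{\overline{\mathbf Q}}
\newcommand\Rats{{\mathbf Q}}
\newcommand\Ints{{\mathbf Z}}
\newcommand\Cpx{{\mathbf C}}
\newcommand\Eb{{\mathbf E}}
\newcommand\EEu{{\EuScript E}}
\newcommand\DEu{{\EuScript D}}
\newcommand\FEu{{\EuScript F}}
\newcommand\NEu{{\EuScript N}}
\newcommand\PEu{{\EuScript P}}
\newcommand\SEu{{\EuScript S}}
\newcommand\TEu{{\EuScript T}}
\newcommand\afr{{\mathfrak a}}
\newcommand\pfr{{\mathfrak p}}
\newcommand\Pfr{{\mathfrak P}}
\newcommand\ord{\operatorname{ord}}
\newcommand\Div{\operatorname{div}}
\newcommand\Spec{\operatorname{Spec}}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

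\title{Factorization and common zeros of $E$--functions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every nonzero Siegel $E$--function factors, in an essentially unique way,
into irreducible $E$--functions and simple exponential sums, as conjectured by Fischler and Rivoal.
Denominators and growth are controlled by a $p$--adic estimate and
Borel--Laplace summation.
We then show that the greatest common divisor of two $E$--functions accounts for all
of their common zeros outside a set of density zero.
\end{abstract}

\maketitle

\section*{Introduction}

A sequence can be encoded by the ordinary generating function $F=\sum a_nz^n$
or by the exponential generating function $\EEu F=\sum a_nz^n/n!$.
Dykema and Yan~\cite{DY} used the transform $\EEu$ to compute binomial convolutions
\[
\Big(\sum_ia_iz^i\Big)\odot\Big(\sum_jb_jz^j\Big)=\sum_{i,j}\binom{i+j}i a_ib_jz^{i+j}.
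\]
Their point was that $\EEu$ turns $\odot$ into multiplication and turns a rational function
into a finite sum of exponentials.
Here we take $\odot$--products apart,
for a class of series much larger than the rational ones.

A series $F=\sum a_nz^n$ with coefficients in $\Qb\subset\Cpx$ is a {\em $G$--function} if
it is holonomic (i.e.\ satisfies a nonzero linear differential equation over $\Qb(z)$)
and if there is a constant $C$ such that $C^{n+1}$ bounds both the Galois conjugates of $a_n$
and the least common denominator of $a_0,\dots,a_n$.
The entire function $\EEu F$ is then an {\em $E$--function}.
The $E$--functions form a ring $\Eb$, whose units are the functions $ce^{\lambda z}$
with $c\in\Qb^*$ and $\lambda\in\Qb$.
It contains the exponential polynomials over $\Qb$, the Bessel function $J_0$
and the confluent hypergeometric functions with rational parameters.

Factorization into irreducibles fails in $\Eb$, because
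$e^z-c=(e^{z/2}-\sqrt c)(e^{z/2}+\sqrt c)$ can be split forever.
Call an $E$--function {\em simple}, with {\em support} $\Rats\beta$, if it is a unit times
\[
z^{-\omega}P(e^{\beta z}),
\]
where $\beta\in\Qb^*$, where $P\in\Qb[X]$ is nonconstant with $P(0)\ne0$, and where
$\omega$ is the order of $P(e^{\beta z})$ at the origin.
(The factor $z^{-\omega}$ is needed because $z$ divides $e^z-1$ in $\Eb$.)
Ritt~\cite{R} proved that, for exponential sums, polynomials in a single exponential
are the only obstruction to unique factorization.
This was extended to exponential polynomials by MacColl~\cite{M}; see also~\cite{EP}.
Fischler and Rivoal~\cite[\S5]{FR} conjectured that Ritt's theorem extends to $\Eb$:
every nonzero $E$--function should have a factorization
\begin{equation}
\label{eq:fact}
f=u\,s_1\cdots s_m\,h_1\cdots h_n,
\end{equation}
unique up to order and units, with $u$ a unit, the $s_i$ simple with distinct supports,
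and the $h_j$ irreducible.
As far as we know, the only earlier result of this kind for general $E$--functions
is that of Beukers~\cite{Be}, by which algebraic zeros can be divided out.

In this paper, we will prove this conjecture.
In particular, two nonzero $E$--functions $f$ and $g$ have a greatest common divisor $d$.
Jossen conjectured that $f/d$ and $g/d$, being without a common nonunit factor,
have no common zero, (cf.~\cite[Conjecture 1.1(ii)]{FR}).
We do not prove that, but we will show
\begin{equation}
\label{eq:dens}
\sum_{|\xi|\le r}\min(\ord_\xi f,\ord_\xi g)=\sum_{|\xi|\le r}\ord_\xi d+o(r)\qquad(r\to\infty).
\end{equation}

Following Andr\'e~\cite{A} and Beukers~\cite{Be}, we place finitely many $E$--functions in
a Picard--Vessiot ring, where they become regular functions on an algebraic group.
Two difficulties then arise.
First, a hypersurface in the group may split when the ring is enlarged.
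This is handled by Kummer theory, as in Ritt's theorem and its geometric form in~\cite{Z}.
Second, only a multiple of the hypersurface need be defined by one equation, and extracting
a root of that equation can spoil the denominators, a difficulty noted in~\cite[\S3.2]{FR}.
We overcome it with a truncated and quantitative form of the classical principle that an
unramified root of order prime to $p$ converges on a whole $p$--adic disc, (cf.~\cite{DR}).
The proof of~\eqref{eq:dens} adapts a dimension count of Corvaja and Zannier~\cite{CZ}, which
Levin and Wang~\cite{LW} applied to polynomials in entire functions without zeros.

In~\S\ref{sec:fps}, the estimate for denominators of roots is proved.
In~\S\ref{sec:rings}, the Picard--Vessiot rings are introduced and the splitting of their
prime ideals is bounded.
In~\S\ref{sec:fact}, the factorization~\eqref{eq:fact} is established and some examples are given.
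In~\S\ref{sec:zeros}, we use Wronskians to prove~\eqref{eq:dens}.

\section{Formal power series}
\label{sec:fps}

Let $\PEu=\bigcup_q\Qb((z^{1/q}))$ be the field of Puiseux series.

\begin{defi}\rm
Let $\DEu_0$ be the set of series $\sum a_nz^n/n!$ whose coefficients lie in a number field
and for which $a_0,\dots,a_N$ have a common denominator of size $e^{O(N)}$.
Let $\DEu\subset\PEu$ be the set of finite sums of terms $z^\alpha\phi$
with $\alpha\in\Rats$ and $\phi\in\DEu_0$.
\end{defi}

Let $K$ be a number field and let $t=z^{1/q}$.
If $v$ is a finite place of $K$ above the prime $p$, normalize it by $|p|_v=1/p$.
For $N\ge2$ and $\phi=\sum\phi_jt^j\in K[[t]]$, put
\[
\rho=\begin{cases}p^{-1/(q(p-1))}&\text{if }p\le N\\1&\text{if }p>N,\end{cases}
\qquad\qquad
\|\phi\|_{v,N}=\max_{j\le N}|\phi_j|_v\,\rho^j.
\]

\begin{prop}
\label{prop:D}
\begin{enumerate}
\item
$\DEu$ is a ring containing $\Eb$ and $\Qb(z)$, and $\DEu\cap\Qb[[z]]=\DEu_0$.
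\item
A series $\phi\in K[[t]]$ lies in $\DEu$ if and only if $\sum_v\log^+\|\phi\|_{v,N}=O(N)$.
\end{enumerate}
\end{prop}
\begin{proof}
We have $(\EEu F_1)(\EEu F_2)=\EEu(F_1\odot F_2)$, and $\odot$ has integer structure constants.
So $\DEu_0$ is a ring.
It contains $\Eb$ and $1/(z-\xi)$ for $\xi\in\Qb^*$.
Since $\operatorname{lcm}(1,\dots,N)=e^{O(N)}$, a power series $\phi$ lies in $\DEu_0$
if and only if $z\phi$ does.
This gives~(i).

For~(ii), separating the exponents modulo $q$ shows that $\phi\in\DEu$ if and only if
\[
\sum_v\log^+\max_{j\le N}\big|\lfloor j/q\rfloor!\,\phi_j\big|_v=O(N).
\]
If $p>N$, then $|\lfloor j/q\rfloor!|_v=1=\rho^j$ for $j\le N$.
If $p\le N$, then by Legendre's formula the logarithms of these two numbers differ
by at most $3\log N$.
There are $O(N/\log N)$ places of the second kind.
\end{proof}

\begin{prop}
\label{prop:root}
Let $y_1,\dots,y_n\in\PEu$ and let $M\ge1$.
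Suppose that every monomial of degree $M$ in $y_1,\dots,y_n$ lies in $\DEu$,
and that $\sum c_iy_i^M=1$ for some $c_i\in\DEu$.
Then $y_1,\dots,y_n\in\DEu$.
\end{prop}
\begin{proof}
The coefficients of $y_i$ lie in a number field, because those of $y_i^M$ do.
After reordering the $y_i$ and multiplying them by a common power of $z$, we may assume
$y_i\in K[[t]]$, $y_1(0)\ne0$ and $c_i\in K((t))$, for suitable $K$ and $q$.
Choose $e$ with $t^ec_i\in K[[t]]$ for all $i$, and choose $B\in K[t]$ such that
$1-By_1^M=t^e\psi$ with $\psi\in K[[t]]$.
Then $\psi\in\DEu$ and $1=By_1^M+\sum\psi t^ec_iy_i^M$.
So we may also assume $c_i\in K[[t]]$.

Put $w_i=c_iy_i^{M-1}$ and regard $y$ and $w$ as column vectors, so that $w^Ty=1$.
Let $\FEu$ be the finite set consisting of the entries of $yw^T$, the monomials of degree $M$ in $y$,
and the monomials of degree $M$ in $w$.
Then $\FEu\subset\DEu$.
By Proposition~\ref{prop:D}(ii), it will suffice to show, for all $v$ and $N$, that
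\begin{equation}
\label{eq:local}
\log\|y_i\|_{v,N}\le(M+7)\max_{\phi\in\FEu}\log^+\|\phi\|_{v,N}-2N\log|M|_v.
\end{equation}

Fix $v$ and $N$, and let $\ell\in\Rats\log p$ be larger than the maximum in~\eqref{eq:local}.
For $r\in p^\Rats$, let $\TEu_r$ be the ring of power series over $\Cpx_p$ converging on the disc $|t|\le r$.
It is a principal ideal domain, and its Gauss norm $|\cdot|_r$ is multiplicative.
The norm of a matrix will be the largest norm of its entries.
Write $\equiv$ for congruence modulo $t^{N+1}$, and note that
\begin{equation}
\label{eq:shrink}
\phi\in\TEu_r,\quad\phi\equiv0,\quad r'\le r\quad\Longrightarrow\quad
|\phi|_{r'}\le(r'/r)^{N+1}|\phi|_r.
\end{equation}

Let $X_0$ be the truncation of the idempotent matrix $yw^T$ to degree $N$, and let $\Delta=X_0^2-X_0$.
Then $\Delta\equiv0$ and $|\Delta|_\rho\le e^{2\ell}$.
By~\eqref{eq:shrink}, $|\Delta|_{r_1}<1$ for $r_1=\rho e^{-3\ell/N}$.
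The series $\gamma(x)=(1-(1+4x)^{-1/2})/2$ lies in $x\Ints[[x]]$, so we may put
\[
X=X_0+(1-2X_0)\gamma(\Delta)\in M_n(\TEu_{r_1}).
\]
Since $2X-1=(2X_0-1)(1+4\Delta)^{-1/2}$ and $(2X_0-1)^2=1+4\Delta$, the matrix $X$ is idempotent.
Moreover, $X\equiv yw^T$ and $|X|_{r_1}\le e^\ell$.
The trace of $X$ at $t=0$ is $1$, so $X$ has rank one.
As $\TEu_{r_1}$ is principal, $X=ab^T$ for column vectors $a,b$ over $\TEu_{r_1}$,
which we may scale so that $|a|_{r_1}=1$ and $|b|_{r_1}\le e^\ell$.

Put $\phi=b^Ty$ and $\phi^*=w^Ta$.
Then
\[
y=yw^Ty\equiv\phi\,a,\qquad\phi^*\phi=w^TXy\equiv1.
\]
Expand $\phi^M$ and $(\phi^*)^M$, and replace the monomials in $y$ and in $w$ by their truncations.
This gives $\Phi,\Phi^*\in\TEu_{r_1}$ with
\[
\Phi\equiv\phi^M,\qquad\Phi\Phi^*\equiv1,\qquad
|\Phi|_{r_1}\le e^{(M+1)\ell},\qquad|\Phi^*|_{r_1}\le e^\ell.
\]
By~\eqref{eq:shrink}, $|\Phi\Phi^*-1|_{r_2}<1$ for $r_2=r_1e^{-(M+2)\ell/N}$.
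Hence $\Phi$ is a unit of $\TEu_{r_2}$, and so
$\Phi=\Phi(0)(1+\Psi)$ with $\Psi(0)=0$ and $|\Psi|_{r_2}<1$.
Therefore,
\[
y\equiv\phi(0)\,(1+\Psi)^{1/M}a,\qquad|\phi(0)|\le e^{2\ell}.
\]
The numbers $M^{2j}\binom{1/M}j$ are integers, so $|(1+\Psi)^{1/M}|_{r_3}\le1$ for $r_3=|M|_v^2\,r_2$.
It follows that
\[
\|y_i\|_{v,N}\le e^{2\ell}(\rho/r_3)^N=e^{(M+7)\ell}\,|M|_v^{-2N}.
\]
Letting $\ell$ decrease to the maximum, we obtain~\eqref{eq:local}.
\end{proof}

\section{Rings of solutions}
\label{sec:rings}

We will use the following results of Andr\'e~\cite[Th\'eor\`emes 4.2 and 4.3]{A}
and Beukers~\cite[Theorem 2.5 and Proposition 4.1]{Be}.

\begin{thm}[Andr\'e]
\label{thm:A}
Every $E$--function is annihilated by an operator $L\in\Qb[z,d/dz]$, called an $E$--operator,
with the following properties.
\begin{enumerate}
\item
$L$ has no singular points other than $0$ and $\infty$, and $0$ is regular with rational exponents.
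\item
$L$ has a basis of solutions in $\Eb[z^\Rats,\log z]$.
\item
At $\infty$, $L$ has a basis of formal solutions, each equal to some $e^{\lambda z}$, $\lambda\in\Qb$,
times a finite sum of terms $z^\alpha(\log z)^j\sum_nn!\,a_nz^{-n}$,
where $\alpha\in\Rats$ and $\sum a_nz^n$ is a $G$--function.
\end{enumerate}
\end{thm}

\begin{thm}[Beukers]
\label{thm:B}
A nonzero $E$--function $f$ has only finitely many algebraic zeros,
and if $\xi$ is one of them, then $f/(z-\xi)\in\Eb$.
\end{thm}

By (i) and (iii), the Wronskian of a basis as in (ii) has the form $cz^\alpha e^{\lambda z}$
with $c\in\Qb^*$, $\alpha\in\Rats$ and $\lambda\in\Qb$.
Call an $E$--function {\em primitive} if it has no algebraic zero.
By Theorem~\ref{thm:B}, every nonzero $E$--function is uniquely a monic polynomial times a primitive one,
and the Galois conjugates of a primitive function are primitive.
Simple functions are primitive, by the Hermite--Lindemann theorem.

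Let $k=\bigcup_q\Qb(z^{1/q})$, and let $\NEu\subset\DEu[\log z]$ be the ring generated by
$k$, $\Eb$ and $\log z$.
Its elements are meromorphic functions on the Riemann surface of $\log z$,
with poles only above algebraic points.
Let $\tau$ be the differential automorphism of $\NEu$ that multiplies each $z^\alpha$
by $e^{2\pi i\alpha}$ and fixes $\log z$.
An element of $\NEu$ that is free of $\log z$ and is fixed by $\tau$ lies in $\Qb((z))$.
Comparing coefficients gives
\begin{equation}
\label{eq:descent}
\NEu\cap\Qb((z))=\{f/p\mid f\in\Eb,\ 0\ne p\in\Qb[z]\}.
\end{equation}

The transform of a rational function is a finite sum of exponentials.
The next proposition, which is a standard consequence of Borel--Laplace summation,
says that the same is true of a $G$--function in each half--plane, if coefficients
of polynomial growth are allowed.
Call $\theta\in\mathbf R$ {\em generic} if $\lambda e^{i\theta}\notin\mathbf R$ for all $\lambda\in\Qb^*$,
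and let $H_\theta$ be the half--plane $|\arg z-\theta|\le\pi/2$.

\begin{prop}
\label{prop:sums}
For each generic $\theta$ there is a differential $\Cpx$--algebra $\SEu_\theta$ of germs at $\infty$
of holomorphic functions on $H_\theta$, with the following properties.
\begin{enumerate}
\item
If $0\ne\kappa\in\SEu_\theta$, then $|z|^{-C}\le|\kappa(z)|\le|z|^C$ for some $C$ and all large $z\in H_\theta$.
\item
Every $E$--operator has a basis of solutions $\kappa e^{\lambda z}$ with $\kappa\in\SEu_\theta$,
where the $\lambda$ are those of Theorem~\ref{thm:A}(iii).
Moreover, $\NEu\subset\bigoplus_{\lambda\in\Qb}\SEu_\theta e^{\lambda z}$.
\item
If a nonzero $y\in\NEu$ lies in $\SEu_\theta e^{\lambda_\theta z}$ for every generic $\theta$,
then $\lambda_\theta$ does not depend on $\theta$.
\item
The units of $\NEu$ are the functions $ce^{\lambda z}$ with $c\in k^*$ and $\lambda\in\Qb$.
\end{enumerate}
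\end{prop}
\begin{proof}
Recall (cf.~\cite{Ba}) that the series in $1/z$ that are $1$--summable in the direction $\theta$
form a differential algebra containing the convergent series.
Summation is an injective homomorphism, and each sum is asymptotic to its series
in a sector of opening greater than $\pi$ bisected by $\theta$.
Let $\SEu_\theta$ be generated by these sums, by $\log z$ and by the $z^\alpha$, $\alpha\in\Rats$.
Each nonzero element is asymptotic on $H_\theta$ to some $cz^\alpha(\log z)^j$, which gives~(i).

A $G$--function $F=\sum a_nz^n$ has its finite singularities at algebraic points
and grows at most polynomially at $\infty$.
Hence $\sum n!\,a_nz^{-n}$ is $1$--summable in the direction $\theta$, with sum
$z\int_0^{\infty e^{-i\theta}}e^{-z\zeta}F(\zeta)\,d\zeta$.
Summing the formal basis gives~(ii).
The sum over $\lambda$ is direct by~(i), because distinct algebraic $\lambda$ give distinct values of
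$\operatorname{Re}(\lambda z)$ on the ray $\arg z=\theta-\pi/2$.

For~(iii), if $|\theta-\theta'|<\pi$, then $e^{(\lambda_\theta-\lambda_{\theta'})z}$ and its inverse
grow at most polynomially in a sector of positive opening.
So $\lambda_\theta=\lambda_{\theta'}$.

For~(iv), let $y$ be a unit.
It is free of $\log z$, since $\NEu\subset\PEu[\log z]$.
A unit in a group ring of a torsion--free abelian group over a domain is a monomial.
So (ii) and (iii) give a $\lambda$ such that $ye^{-\lambda z}\in\SEu_\theta$ for all generic $\theta$.
Thus, $ye^{-\lambda z}$ is a meromorphic function of some $z^{1/q}$ with polynomial growth at $\infty$.
It is therefore rational, and it lies in $k$ because its coefficients are algebraic.
\end{proof}

\begin{defi}\rm
A {\em solution ring} is the $k$--subalgebra $R$ of $\NEu$ generated by the solutions in $\NEu$ of
finitely many $E$--operators, the derivatives of these solutions,
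and the inverses of the Wronskians of the operators.
\end{defi}

Note that $\tau(R)=R$, and that $R$ together with any finite subset of $\Eb$ is contained in
another solution ring.
The constants of the fraction field of $\NEu$ are $\Qb$, so $R$ is a Picard--Vessiot ring over $k$,
(cf.~\cite[Ch.~1]{PS}).

\begin{prop}
\label{prop:R}
Let $R$ be a solution ring, with differential Galois group $G$.
\begin{enumerate}
\item
$G$ is connected and $R\cong k\otimes\Qb[G]$, with $G$ acting by right translations.
If $R'\supset R$ is a solution ring, then the isomorphisms may be chosen so that the inclusion
is dual to a surjective homomorphism $G'\to G$.
\item
The group $\Lambda=\{\lambda\mid e^{\lambda z}\in R^*\}$ is isomorphic to the character group of $G$.
If $\beta$ is an indivisible element of $\Lambda$ and $c\in k^*$, then $e^{\beta z}-c$ is a prime element of $R$.
\item
Let $\afr$ be an invertible ideal of $R$.
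Then $\afr^M$ is principal for some $M\ge1$.
Whenever $\afr^M=uR$, every $M$th root of $u$ is holonomic.
\end{enumerate}
\end{prop}
\begin{proof}
An element of the fraction field of $R$ that is algebraic over $k$ is unramified over $\Cpx^*$,
and so lies in $k$.
Hence $G$ is connected.
The scheme $\Spec R$ is a $G$--torsor over $k$, and it is trivial because $k$ is a $C_1$--field,
(cf.~\cite[Theorem 1.28 and Corollary 1.32]{PS}).
A $k$--point of $\Spec R'$ trivializes both torsors at once.
This proves~(i).

By Rosenlicht's theorem~\cite{Ro}, a unit of $k\otimes\Qb[G]$ is a character times an element of $k^*$.
With Proposition~\ref{prop:sums}(iv), this identifies $\Lambda$ with the character group.
An indivisible character has connected kernel, so its fibers are reduced and irreducible.
This proves~(ii).

For~(iii), making the semisimple part of $G$ simply connected gives an isogeny $\widetilde G\to G$ such that
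$\widetilde R=\bar k\otimes\Qb[\widetilde G]$ is factorial, (cf.~\cite[Proposition 4.6]{KKLV}).
Write $\afr\widetilde R=\delta\widetilde R$.
Then $\delta$ generates $\afr$ over $k_1\otimes\Qb[\widetilde G]$ for some finite extension $k_1$ of $k$.
This ring is finite and flat over $R$, so the norm of $\delta$ generates a power of $\afr$.

The derivation of $R$ commutes with right translations.
It is therefore $d/dz\otimes1$ plus a right invariant vector field with coefficients in $k$,
and the same formula extends it to $\widetilde R$.
Every element of $\Qb[\widetilde G]$ lies in a finite dimensional space stable under left translations.
Hence every element of $\widetilde R$ satisfies a linear differential equation over $\bar k$.
If $\afr^M=uR$, then $u=\eta\delta^M$ for a unit $\eta$ of $\widetilde R$,
and $\eta'/\eta\in\bar k$ by Rosenlicht's theorem.
In an algebraic closure of the fraction field of $R$, an $M$th root of $u$ is the product
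of $\delta$ and a root $\eta^{1/M}$, and both factors satisfy linear equations over $\bar k$.
So the product satisfies one over a finite extension of $\Qb(z)$, and hence one over $\Qb(z)$.
\end{proof}

By (i), the ring $R$ is regular and $\Spec R'\to\Spec R$ is smooth and surjective.
Thus, if $\Pfr$ is a height one prime of $R'$ and $\pfr=\Pfr\cap R$ is nonzero,
then $\pfr$ has height one and
\begin{equation}
\label{eq:ord}
\ord_\Pfr f=\ord_\pfr f\qquad(0\ne f\in R).
\end{equation}

\begin{prop}
\label{prop:split}
Let $\pfr$ be a height one prime of a solution ring $R$ which is not generated by an element
$e^{\beta z}-c$ with $c\in\Qb^*$.
Then there is a number $B$ such that, in every solution ring $R'\supset R$,
the height one primes above $\pfr$ meet at most $B$ orbits of $\tau$.
\end{prop}
\begin{proof}
Let $K$ be the residue field of $\pfr$.
Let $\lambda_1,\dots,\lambda_s$ be a basis of $\Lambda$, and let $x_j$ be the image of $e^{\lambda_jz}$ in $K$.

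Suppose first that $z,x_1,\dots,x_s$ are multiplicatively dependent modulo $\Qb^*$.
Then $\pfr$ contains $e^{\beta z}-cz^\alpha$ for some indivisible $\beta\in\Lambda$, $c\in\Qb^*$ and $\alpha\in\Rats$.
This element is prime, so it generates $\pfr$.
By hypothesis, $\alpha=a/b$ is nonzero.
Choose $n\ge1$ so that $\beta/n$ is indivisible in the group $\Lambda'$ of $R'$.
The primes above $\pfr$ are generated by
\[
e^{\beta z/n}-\zeta c^{1/n}z^{\alpha/n}\qquad(\zeta^n=1).
\]
Since $\tau^b$ multiplies $\zeta$ by $e^{2\pi ia/n}$, they meet at most $|a|$ orbits.

Suppose now that $z,x_1,\dots,x_s$ are independent modulo $\Qb^*$.
We will bound the number of primes above $\pfr$.
Let $H$ be the kernel of $G'\to G$, let $G''=G'/H^0$, and let $R''=k\otimes\Qb[G'']$.
The fibers of $G'\to G''$ are geometrically connected, so it suffices to count primes in $R''$.
The kernel $C$ of the isogeny $G''\to G$ is central.
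Its subgroup $C_0=C\cap[G'',G'']$ is the kernel of an isogeny onto $[G,G]$.
The latter group is an extension of a semisimple group by a unipotent group,
so its fundamental group has finite order $B_0$, and $|C_0|\le B_0$.

The finite group $C/C_0$ embeds in $G''/[G'',G'']$, which is the product of a torus and a vector group.
So each of its characters extends to a character of $G''$.
Hence $(R'')^{C_0}$ is generated over $R$ by characters of $G''$.
By Proposition~\ref{prop:sums}(iv), it is contained in $R[e^{\lambda_1z/n},\dots,e^{\lambda_sz/n}]$ for some $n$.
The number of primes of $R''$ above $\pfr$ is therefore at most
\begin{equation}
\label{eq:count}
B_0\,n^s\big/\big[K(x_1^{1/n},\dots,x_s^{1/n}):K\big].
\end{equation}

Write $K=K_0(z^\Rats)$, where $K_0$ is finitely generated over $\Qb$ and contains $z$ and the $x_j$.
The group $K_0^*/\Qb^*$ is free abelian, since it embeds in the divisor group of a normal projective model.
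So the subgroup generated by $z,x_1,\dots,x_s$ has finite index $B_1$ in its saturation.
By Kummer theory,
\[
\big[K_0(z^{1/N},x_1^{1/N},\dots,x_s^{1/N}):K_0\big]\ge N^{s+1}/B_1\qquad(N\ge1).
\]
If $n$ divides $N$, it follows that $x_1^{1/n},\dots,x_s^{1/n}$ generate an extension of $K_0(z^{1/N})$
of degree at least $n^s/B_1$.
The same bound then holds over $K$, and~\eqref{eq:count} is at most $B_0B_1$.
\end{proof}

\section{Factorization}
\label{sec:fact}

Let $f$ and $g$ be primitive elements of a solution ring $R$.
Since $R$ is normal, equation~\eqref{eq:descent} and Theorem~\ref{thm:B} give
\begin{equation}
\label{eq:divides}
\Div g\le\Div f\text{ on }\Spec R\quad\Longrightarrow\quad g\text{ divides }f\text{ in }\Eb.
\end{equation}
The converse holds once $R$ is enlarged to contain $f/g$.
In particular, a primitive nonunit has a nonzero divisor.
The following proposition will show that enough divisors come from $E$--functions.

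\begin{prop}
\label{prop:principal}
Let $u$ be a primitive $E$--function in a solution ring $R$, and suppose $uR=\afr^M$ for an ideal $\afr$.
Then $u=d^M$ for some $d\in\Eb$.
\end{prop}
\begin{proof}
Since $u(0)\ne0$, there is a power series $d$ with $d^M=u$, and its coefficients lie in a number field.
It is holonomic by Proposition~\ref{prop:R}(iii).

Let $a_1,\dots,a_n$ generate $\afr$.
The monomials of degree $M$ in the $a_i$, divided by $u$, lie in $R$ and generate the unit ideal.
The elements $r_i=a_i^M/u$ generate an ideal with the same radical, so
\begin{equation}
\label{eq:bezout}
a_i^M=ur_i,\qquad\sum_ic_ir_i=1
\end{equation}
for some $c_i\in R$.
Let $\epsilon:\NEu\to\DEu$ be the ring homomorphism that replaces $\log z$ by $0$.
The series $y_i=\epsilon(a_i)/d$ satisfy the hypotheses of Proposition~\ref{prop:root}.
Hence $y_i\in\DEu$, and
\[
d=d\sum_i\epsilon(c_i)y_i^M=\sum_i\epsilon(c_ia_i)\,y_i^{M-1}\in\DEu.
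\]
This is the required bound on the denominators of $d$.

Finally, let $\sigma\in\operatorname{Gal}(\Qb/\Rats)$ act on $\NEu$ through the coefficients.
The function $u^\sigma$ has no algebraic zeros.
At a point above a transcendental number, all elements of $\NEu$ are holomorphic, so
by~\eqref{eq:bezout} some $r_i^\sigma$ is nonzero there and $\ord u^\sigma=M\ord a_i^\sigma$.
Thus, every zero of $u^\sigma$ has multiplicity divisible by $M$.
It follows that $d^\sigma$ is entire, and it has exponential type because $u^\sigma$ does.
Cauchy's inequalities now bound the coefficients of the finitely many series $d^\sigma$ as required.
\end{proof}

\begin{thm}
\label{thm:gcd}
Any two nonzero $E$--functions $f$ and $g$ have a greatest common divisor $d$ in $\Eb$.
In every solution ring containing $f$, $g$ and $d$, we have $\Div d=\min(\Div f,\Div g)$.
\end{thm}
\begin{proof}
The polynomial and primitive parts may be treated separately, and nonzero polynomials are units in solution rings.
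So assume that $f$ and $g$ are primitive, and let $R$ be a solution ring containing them.
The divisor $Z=\min(\Div f,\Div g)$ is invariant under $\tau$.
By Proposition~\ref{prop:R}(iii), $MZ=\Div u$ for some $M\ge1$ and $u\in R$.
Since $u$ divides $f^M$ in $\PEu[\log z]$, it is free of $\log z$.
Choose $q$ with $\tau^qu=u$, and replace $u$ by $\prod_{j<q}\tau^ju$ and $M$ by $qM$.
Then $u\in\Qb((z))$.
By~\eqref{eq:descent} and Theorem~\ref{thm:B}, after multiplying by a rational function we may assume
that $u$ is a primitive $E$--function.

By Proposition~\ref{prop:principal}, $u=d^M$ with $d\in\Eb$.
By~\eqref{eq:ord}, the equality $\Div d=\min(\Div f,\Div g)$ holds in every solution ring
containing $R$ and $d$, and hence in every one containing $f$, $g$ and $d$.
Now~\eqref{eq:divides} shows that $d$ divides $f$ and $g$.
Any common divisor of $f$ and $g$ is primitive, and~\eqref{eq:divides},
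applied in a large enough solution ring, shows that it divides $d$.
\end{proof}

\begin{thm}
\label{thm:fact}
Every nonzero $E$--function $f$ can be written as
\[
f=u\,s_1\cdots s_m\,h_1\cdots h_n\qquad(m,n\ge0),
\]
where $u$ is a unit, $s_1,\dots,s_m$ are simple with distinct supports,
and $h_1,\dots,h_n$ are irreducible in $\Eb$.
The factors are unique up to order and multiplication by units.
\end{thm}
\begin{proof}
The polynomials $z-\xi$ are irreducible, so for existence we may assume that $f$ is primitive.
Take a solution ring $R$ containing $f$.
Divide $f$ by each prime element $e^{\beta z}-c$, $c\in\Qb^*$, as often as is possible in $R$.
Group these factors according to $\Rats\beta$ and remove their zeros at the origin.
This gives
\[
f=s_1\cdots s_m\,f_1,
\]
with the $s_i$ simple and of distinct supports.
By~\eqref{eq:divides}, $f_1$ is an $E$--function.
Each of the finitely many height one primes $\pfr$ containing $f_1$ satisfies the hypothesis of
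Proposition~\ref{prop:split}, with a bound $B_\pfr$.

Suppose $f_1=g_1\cdots g_n$ with nonunits $g_j\in\Eb$, and let $R'\supset R$ be a solution ring containing them.
Each $g_j$ is primitive, so its divisor on $\Spec R'$ is nonzero, effective and invariant under $\tau$.
Choose one prime $\Pfr$ from each orbit of $\tau$ in the support of $\Div f_1$.
Using~\eqref{eq:ord}, we have
\[
n\le\sum_\Pfr\sum_j\ord_\Pfr g_j=\sum_\Pfr\ord_\Pfr f_1\le\sum_\pfr B_\pfr\ord_\pfr f_1.
\]
The right hand side does not depend on $R'$.
So either $f_1$ is a unit or it has a factorization into a maximal number of nonunits, which are then irreducible.

For uniqueness, we first show that every nonunit divisor $g$ of a simple function $s$ is simple, with the same support.
Take a solution ring containing $s$, $g$ and $s/g$, in which $\Lambda$ meets the support of $s$
in a nonzero group $\Ints\beta$ and $s$ is a unit times a polynomial in $e^{\beta z}$.
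Then $s$ is a unit times a product of prime elements $e^{\beta z}-c_i$.
So $g$ is a subproduct times $ce^{\lambda z}$, with $c\in k^*$.
As $g$ is a primitive power series, $c$ is a constant times the power of $z$ that cancels the zero at the origin.
Thus, $g$ is simple, as claimed.
No simple function is irreducible, as one sees by factoring it as a polynomial in $e^{\beta z/2}$.
Hence no irreducible $E$--function divides a simple one.

By Theorem~\ref{thm:gcd}, irreducible elements of $\Eb$ are prime.
Given two factorizations of $f$, we can therefore cancel their irreducible factors in pairs,
up to units.
What remains is an equality between two products of simple functions, up to a unit.
In a large enough solution ring, both sides are products of prime elements $e^{\beta z}-c$.
Two such elements with $\Rats\beta\ne\Rats\beta'$ are not associates, since exponentials are linearly independent over $k$.
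So the two sides have the same supports, and the factors of equal support have the same divisor.
By~\eqref{eq:divides}, they agree up to a unit of $\Eb$.
\end{proof}

Applying $\EEu^{-1}$, we obtain a unique factorization theorem for $G$--functions under the operation $\odot$.
The argument also gives a test for irreducibility.

\begin{examples}\rm
\label{ex}
(a) The function $e^z-z$ is primitive.
In any solution ring containing $e^z$, its prime factors $e^{z/n}-\zeta z^{1/n}$ are distinct and form one orbit of $\tau$.
Hence it is irreducible in $\Eb$.
For $e^z-z^2$ there can be two orbits, and these give the factors $e^{z/2}\pm z$.

\smallskip\noindent
(b) Let $\alpha\in\Rats$ be neither a negative integer nor in $\frac12+\Ints$, and let
\[
j_\alpha(z)=\Gamma(\alpha+1)(z/2)^{-\alpha}J_\alpha(z).
\]
This $E$--function is primitive, by Siegel's theorem.
Its differential equation has Galois group $\mathrm{SL}_2$ over $k$, (cf.~\cite{K}), and $j_\alpha$ is an entry of a fundamental matrix.
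The vanishing of one matrix entry defines a reduced and irreducible hypersurface in $\mathrm{SL}_2$.
A surjection from a connected group onto $\mathrm{SL}_2$ has connected kernel,
so $j_\alpha$ is prime in every large enough solution ring.
Hence $j_\alpha$ is irreducible in $\Eb$.
\end{examples}

\section{Common zeros}
\label{sec:zeros}

Equation~\eqref{eq:dens} follows by applying the next theorem to $f/d$ and $g/d$.

\begin{thm}
\label{thm:zeros}
If $f$ and $g$ are nonzero $E$--functions with no common nonunit factor, then
\[
n(r):=\sum_{|\xi|\le r}\min(\ord_\xi f,\ord_\xi g)=o(r).
\]
\end{thm}
\begin{proof}
Let $R$ be a solution ring containing $f$ and $g$, let $D=\dim R$, and let $I=fR+gR$.
If $I=R$, then all common zeros are algebraic, so there are finitely many.
Otherwise, $I$ has height at least two, by Theorem~\ref{thm:gcd}.

Let $V\subset R$ be the $\Qb$--span of $1$, $z$, the inverse Wronskians of the operators $L$ defining $R$,
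and the functions $y^{(j)}$ with $y\in\NEu$, $Ly=0$ and $0\le j<\operatorname{order}L$.
Let $V_N$ be the span of the products of $N$ elements of $V$, and put
\[
U_N=V_N\cap I,\qquad c_N=\dim V_N/U_N.
\]
The space $V$ contains $D+1$ elements that are algebraically independent over $\Qb$.
On the other hand, the image of $\Qb[V]$ in $R/I$ is a finitely generated $\Qb$--algebra of dimension at most $D-1$.
Therefore,
\begin{equation}
\label{eq:dims}
\dim V_N\ge\frac{N^{D+1}}{(D+1)!},\qquad c_N=O(N^{D-1}).
\end{equation}

Fix $N$ so large that $U_N\ne0$, and let $W\ne0$ be the Wronskian of a basis of $U_N$.
The space $U_N$ is stable under $\tau$ and under the substitution $\log z\mapsto\log z+1$.
So each of these automorphisms multiplies $W$ by a constant.
Hence $W$ is free of $\log z$, and by~\eqref{eq:descent},
\[
W=z^\alpha W_0/p\qquad(\alpha\in\Rats,\ W_0\in\Eb,\ p\in\Qb[z]).
\]
If $\xi$ is transcendental, then all elements of $U_N$ vanish above $\xi$ to order at least
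$\min(\ord_\xi f,\ord_\xi g)$.
Consequently,
\begin{equation}
\label{eq:vanish}
\ord_\xi W_0\ge(\dim U_N)\min(\ord_\xi f,\ord_\xi g).
\end{equation}

We now bound the growth of $W$.
Let $\theta$ be generic.
By Proposition~\ref{prop:sums}(ii), the complex span of $V_N$ has a basis
$v_i=\kappa_ie^{\lambda_iz}$ with $\kappa_i\in\SEu_\theta$ and $|\lambda_i|\le AN$,
where $A$ depends only on $V$.
The Wronskian of a $\Qb$--basis of $V_N$ then lies in $\SEu_\theta e^{\mu z}$, where $\mu=\sum_i\lambda_i$.
By Proposition~\ref{prop:sums}(iii), $\mu$ does not depend on $\theta$.
By multilinearity, $W$ is a linear combination of the Wronskians of the families $(v_i)_{i\notin J}$,
where $J$ runs over the sets of $c_N$ indices.
Each of these lies in
\[
\SEu_\theta\exp\Big(\big(\mu-\sum_{i\in J}\lambda_i\big)z\Big).
\]
Three half--planes $H_\theta$ cover all directions.
It follows that the entire function $W_0e^{-\mu z}$ has exponential type at most $c_NAN$.
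By Jensen's formula, it has at most $e\,c_NAN\,r+o(r)$ zeros in the disc $|z|\le r$.
Combining this with~\eqref{eq:dims} and~\eqref{eq:vanish}, we have
\[
\limsup_{r\to\infty}\frac{n(r)}r\le\frac{e\,c_NAN}{\dim U_N}=O(1/N).
\]
Letting $N\to\infty$ finishes the proof.
\end{proof}

For example, an irreducible $E$--function $h$ has a zero, and so does not divide $h'$.
By Theorem~\ref{thm:zeros}, only $o(r)$ of its zeros in the disc $|z|\le r$ are multiple.
Again, let $j_\alpha$ be as in Examples~\ref{ex}(b).
If an $E$--function $f$ vanishes on a subset of the zeros of $j_\alpha$ having positive upper density,
then $f/j_\alpha$ is an $E$--function.
Fischler and Rivoal~\cite{FR} conjecture that one common zero is enough for this.
The dimension count above cannot detect a single transcendental zero,
so that conjecture, like Jossen's, is not settled here.

\end{document}
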